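\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{fullpage}
\newtheorem{teor}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem*{hmw}{Hassainia--Masmoudi--Wheeler's Theorem}
\theoremstyle{definition}
\newtheorem*{remark}{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\ep}{\varepsilon}

\begin{document}
\title{Optimal boundary regularity of rotating vortex patches}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We find the exact regularity of a rotating vortex patch that is close to the circle in the Lipschitz norm. No symmetry is assumed and the required closeness is an absolute constant. Unless the patch is a disc or an ellipse, it lies on the $m$-fold Burbea curve for some $m\ge3$, and its exterior conformal map continues analytically to a region $|w|>\rho$ whose boundary carries exactly $m$ singularities, all square root branch points. In terms of the amplitude $\xi$, the number $\rho^m$ is comparable to $\xi/((m\xi)^{-2/(m-2)}-1)$, uniformly in $m$. The description of the singularities holds along the whole of each global bifurcation curve.
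\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

The vorticity $\omega$ of a planar ideal fluid solves
$$
\partial_t\omega+v\cdot\nabla\omega=0,\qquad v=\nabla^\perp\psi,\qquad \Delta\psi=\omega .
$$
By Yudovich's theorem the characteristic function of a bounded domain $D$ evolves into that of a domain $D_t$. One calls $D$ a rotating vortex patch, or V-state, if $D_t=e^{i\Omega t}D$. Discs and Kirchhoff's ellipses are the classical examples. Deem and Zabusky \cite{DZ} computed others, and Burbea \cite{B} obtained them as curves of $m$-fold symmetric patches leaving the disc at $\Omega=(m-1)/2m$.

Hmidi, Mateu and Verdera \cite{HMV} completed Burbea's proof and showed that an $m$-fold V-state has $C^\infty$ boundary if its exterior conformal map is within some $\ep_0(m)$ of the identity in $C^1$. Castro, C\'ordoba and G\'omez-Serrano \cite{CCG} proved analyticity on the local curves. Hassainia, Masmoudi and Wheeler \cite{HMW} continued the curves globally and proved analyticity along them. Wang, Zhang and Zhou \cite{WZZ} showed that a Lipschitz V-state is smooth except at finitely many right angles, and Huang, Tong and Zheng \cite{HTZ} constructed V-states with such angles. Y.~Huang \cite{Hu} proved that near the disc and near $\Omega=1/4$ there are only discs and ellipses.

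These regularity results stop at analyticity. Write the exterior conformal map as
$$
\Phi(w)=\gamma\Big(w+\sum_{n\ge0}a_nw^{-n}\Big),\qquad \gamma>0,\qquad \rho=\limsup_{n\to\infty}|a_n|^{1/n}.
$$
Analyticity of the boundary gives $\rho<1$, and for an ellipse $\rho=0$. What remains is to find $\rho$ and the behaviour of $\Phi$ on $|w|=\rho$. To our knowledge this has not been done for any V-state other than discs and ellipses.

Our main result, Theorem \ref{main} in section 5, does it for every V-state satisfying the hypothesis of \cite{HMV}, with the symmetry assumption removed and with $\ep_0$ an absolute constant. Apart from discs and ellipses, such a patch is $m$-fold symmetric for some $m\ge3$ and, after a rotation,
$$
a_{nm-1}\sim b\,n^{-3/2}\rho^{nm}\quad(n\to\infty),\qquad
\rho^m\asymp\frac{\xi}{(m\xi)^{-2/(m-2)}-1},
$$
where $b>0$ and $\xi$ is the amplitude of the boundary. We also identify the constant in the second relation, both for fixed $m$ and for large $m$. For fixed $m$ the radius $\rho$ is of order $\xi^{1/(m-2)}$, much smaller than the order $\xi^{1/m}$ suggested by counting powers in the bifurcation expansion. The first relation needs no smallness: in section 4 we prove it on the whole of the curves of \cite{HMW}. Section 2 contains the equations, and section 3 shows that every V-state near the circle lies on one of those curves.

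Several ideas come from the theory of water waves. In section 3 we treat the angle as a time variable, in the spirit of Kirchg\"assner \cite{K}, and use an analogue of the flow force of Benjamin and Lighthill \cite{BL}. Analytic continuation of Stokes waves was studied by Tanveer \cite{T} and by Plotnikov and Toland \cite{PT}. The use of the Schwarz function for patches is classical \cite{Sa}, and so is the passage from positive coefficients to a square root singularity \cite{FS}.

The letter $C$ and the constants implicit in $O(\cdot)$ and $\asymp$ are absolute unless we say otherwise.

\section{The equations of V-states}

Throughout, $D$ is a bounded Jordan domain of area $\pi$ containing the origin, and
$$
\psi=\frac1{2\pi}\log|\cdot|*\chi_D,\qquad \lambda=1-2\Omega .
$$
We say that $D$ is a V-state if, for a suitable constant $c_0$,
$$
\Psi=\psi-\frac\Omega2|z|^2-c_0\quad\text{vanishes on }\partial D.
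$$
For smooth boundaries this is equivalent to rigid rotation \cite[section 2]{HMV}, and then $0<\lambda<1$ unless $D$ is a disc \cite{GPSY}. Note that $\Delta\Psi=\lambda$ in $D$ and $\Delta\Psi=\lambda-1$ outside $\overline D$. We will use the following result from \cite{HMW}.

\begin{hmw}
For each $m\ge3$ there is a curve of V-states $(D_m(s),\lambda(s))$, $s\ge0$, continuous in the $C^1$ topology, with these properties.
\begin{enumerate}
\item[(a)] $D_m(0)$ is the unit disc and $\lambda(0)=1/m$.
\item[(b)] For $s>0$ the boundary is an analytic polar graph $r=r(\theta)$, where $r$ is even and $2\pi/m$-periodic, and $r'<0$ on $(0,\pi/m)$.
\item[(c)] If the patches are scaled so that $\gamma=1$, the minimum of $\partial_r\Psi$ on the boundary tends to $0$ as $s\to\infty$.
\end{enumerate}
\end{hmw}

For the rest of this section let $D=D_m(s)$, scaled to have area $\pi$, and put $r_0=r(0)=\max r$. Let $S$ be the Schwarz function, which is holomorphic near $\partial D$ and equals $\bar z$ on $\partial D$. The functions
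$$
S_+=\bar z-4\partial_z\psi\ \text{ in }D,\qquad S_-=4\partial_z\psi\ \text{ outside }\overline D
$$
are holomorphic, continue across $\partial D$, and satisfy $S=S_++S_-$. By symmetry
$$
S_+(z)=\sum_{k\ge1}u_kz^{mk-1}\ \text{ near }0,\qquad S_-(z)=\sum_{k\le0}u_kz^{mk-1}\ \text{ for }|z|>r_0 .
$$
The moments $u_k$ are real and continuous in $s$, and $u_0=1$. Green's formula gives
\begin{equation}\label{u1}
u_1=-\frac1\pi\int_{\mathbb C\setminus D}z^{-m}\,dA=\frac1\pi\int_0^{2\pi}\frac{1-r(\theta)^{2-m}}{m-2}\cos m\theta\,d\theta ,
\end{equation}
so that $u_1>0$ for $s>0$, by (b).

Let $H$ be the primitive of $S_+$ vanishing at $0$. In $D$ we have $4\partial_z\Psi=\lambda\bar z-S_+$, so $4\Psi-\lambda|z|^2+2\operatorname{Re}H$ is constant. The V-state equation therefore reads
\begin{equation}\label{F}
F(z,S(z))=c,\qquad\text{where}\quad F(z,\zeta)=\lambda z\zeta-H(z)-H(\zeta),
\end{equation}
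with $c$ a real constant. It holds on $\partial D$ and persists under analytic continuation. Differentiating it we get
\begin{equation}\label{ode}
\big(\lambda z-S_+(S)\big)\,S'=S_+(z)-\lambda S=(1-\lambda)S-S_-(z).
\end{equation}
On $\partial D$ the derivative $S'$ is the square of the conjugate of the unit tangent, and the tangent is never radial. Together with Hopf's lemma for $\Psi$ at the point $r_0$, this gives
\begin{equation}\label{crest}
\partial_r(|z|-|S|)>0\ \text{ on }\partial D,\qquad S(r_0)=r_0,\qquad S'(r_0)=-1,\qquad S_+(r_0)<\lambda r_0 .
\end{equation}

\section{Rigidity of V-states near the circle}

Our closeness assumption is
\begin{equation}\label{hyp}
\big||z|-|z'|\big|\le\ep_0\big(\lambda+|z-z'|\big),\qquad z,z'\in\partial D .
\end{equation}
It holds if $\Phi/\gamma$ is within a small multiple of $\ep_0$ of the identity in $C^1(\mathbb T)$, which is the hypothesis of \cite{HMV}. It also holds for any Jordan curve, however rough, lying in a centred annulus of width $\ep_0\lambda$. We define the amplitude of $D$ by
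$$
\xi=\tfrac12\big(\max_{\partial D}|z|-\min_{\partial D}|z|\big).
$$

\begin{teor}\label{rigid}
There is an absolute constant $\ep_0>0$ such that every V-state with $0<\lambda<1$ satisfying \eqref{hyp} is a disc, an ellipse, or a rotation of $D_m(s)$ for some $m\ge3$ and $s>0$. In the last case $\ep:=m\xi$ tends to $0$ with $\ep_0$, uniformly in $D$, and the patch $D_m(s)$ satisfies
\begin{equation}\label{shape}
m\lambda=1+O(\ep^{1/2}),\qquad r(\theta)=1+\xi\cos m\theta+O(\xi\ep^{1/2}).
\end{equation}
\end{teor}

The difficulty is that $\lambda$ may be arbitrarily small, and the eigenvalues $1/m$ accumulate at $0$. We will attach to each nearly circular V-state an integer and a conserved quantity, and show that these determine the patch.

\subsection{Flatness at the scale $\lambda$}

\begin{lemma}\label{flat}
Let $d=\max_{\partial D}||z|-1|$. Under \eqref{hyp}, $d/\lambda\to0$ as $\ep_0\to0$, uniformly in $D$.
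\end{lemma}

\begin{proof}
Since $D$ has area $\pi$, its boundary meets the unit circle, and \eqref{hyp} gives $d\le C\ep_0$. Suppose that along a sequence $\ep_0\to0$ and $\lambda/d\to l<\infty$. After rotating and passing to a subsequence, $z_0=1\pm d$ lies on $\partial D$, with a fixed sign.

In $D$ the function $\Psi$ differs from $\lambda|z|^2/4$ by a bounded harmonic function. The same holds outside $\overline D$ with $Q(|z|)$ in place of $\lambda|z|^2/4$, where $Q(r)=\frac12\log r-\frac\Omega2r^2$. We have
$$
Q'(r)=\tfrac\lambda2-(r-1)+o(d)\qquad\text{for }|r-1|\le3d .
$$
By \eqref{hyp}, the boundary values of both harmonic functions differ from their values at $z_0$ by $O\big(d\min\{d,\ep_0(d+|z-z_0|)\}\big)$, with a constant depending on $l$. By Beurling's estimate \cite{GM}, the harmonic measure of $\partial D\setminus B(z_0,Kd)$ from a point of $B(z_0,2d)$ is at most $CK^{-1/2}$, on either side of $\partial D$, as long as $Kd\le1/2$. Hence both harmonic functions are constant up to $o(d^2)$ in $B(z_0,2d)$.

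It follows that $U(\zeta)=d^{-2}\Psi(z_0+d\zeta)$ is bounded for $|\zeta|<2$. As $|\Delta U|\le1$, a subsequence converges in $C^1_{\rm loc}$. By \eqref{hyp} the positive axis meets $\partial D$ only within $o(d)$ of $z_0$. So on the real axis the limit is $lx/2$ for $x<0$ and $(l/2\mp1)x-x^2/2$ for $x>0$. This is not $C^1$, a contradiction.
\end{proof}

\subsection{The equation on a cylinder}

From now on we consider V-states with $0<\lambda\le1$ for which
$$
0<a:=\lambda^{-1}\max_{\partial D}\big|\log|z|\big|\le a_*,
$$
where $a_*$ is a small absolute constant. Put $z=e^{\lambda(y+ix)}$, so that all functions have period $L=2\pi/\lambda$ in $x$. Define $P(y)$ by
$$
P(0)=0,\qquad P'(0)=\tfrac12,\qquad P''=e^{2\lambda y}(\chi_{\{y<0\}}-1+\lambda).
$$
Then $\lambda^2P$ is the function $\Psi$ of the unit disc with the same $\lambda$. Hence $W=\lambda^{-2}\Psi-P$ is bounded, its gradient decays exponentially as $|y|\to\infty$, and
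$$
\Delta W=\mu:=e^{2\lambda y}(\chi_D-\chi_{\{y<0\}}),\qquad W+P=0\ \text{ on }\partial D .
$$
Since $\mu$ is supported in the strip $|y|\le a$, interior estimates give $\|\nabla W\|_\infty\le C\|W\|_\infty+Ca\log(1/a)$. The maximum of $|W|$ is attained in this strip, and every vertical line meets $\partial D$. So $\|W\|_\infty\le Ca+2a\|\nabla W\|_\infty$, and therefore
\begin{equation}\label{apriori}
\|W\|_\infty\le Ca,\qquad\|\nabla W\|_\infty\le Ca^{1/2}.
\end{equation}
Thus $\partial_y(W+P)\ge1/4$ in the strip, and $D=\{y<h(x)\}$ for a $C^1$ function $h$. A subscript $0$ will denote the trace on $y=0$. The boundary condition gives
\begin{equation}\label{bc}
g:=2W_0+h=O(a^{3/2}).
\end{equation}

\subsection{Linear estimates}

For a function $w(x,y)$ set
$$
N(w)(x)=|w(x,0)|+\|\nabla w(x,\cdot)\|_{L^2(\R)},\qquad\|w\|=\sup_xN(w)(x).
$$
Then $|w(x,y)-w_0(x)|\le|y|^{1/2}\|w\|$. Consider the kernel
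$$
\G(x,y,y')=\frac1{4\pi}\int_0^\infty e^{-t}\log\frac{x^2+(|y|+|y'|+t)^2}{x^2+(y-y')^2}\,dt .
$$
Its Fourier transform in $x$ is $\frac1{2|k|}\big(e^{-|k||y-y'|}-\frac{e^{-|k|(|y|+|y'|)}}{1+|k|}\big)$. So it is the Green function of $-\Delta+2\ell$, where $\ell$ is length measure on $y=0$. We write $\G\nu$ for the potential of $\nu$, and $Tf=\G(f\ell)$. The multiplier of $T$ is $e^{-|k||y|}/(2+2|k|)$. The operator $-\Delta+2\ell$ annihilates no nonzero bounded periodic function, and so
\begin{equation}\label{rep}
W=2TW_0-\G\mu .
\end{equation}

Let $|y'|\le1$ and $\varrho^2=x^2+(y-y')^2$. For $y$ of fixed sign, the logarithm in $\G$ is a difference of two logarithmic potentials. Their poles are at most $2+t$ apart, and both are at distance at least $\varrho$ from $(x,y)$. Hence
$$
|\nabla\G|+\varrho|\nabla\partial_x\G|\le C\min(\varrho^{-1},\varrho^{-2}),\qquad|\nabla\partial_{y'}\G|\le C\varrho^{-2}.
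$$
On $y=0$ one has directly $\G+|x\partial_x\G|\le C\log(1+x^{-2})$ and $|\partial_{y'}\G|\le C|x|^{-3/2}$. Integrating in $y$ we obtain
\begin{equation}\label{kernel}
N(\G)+|x|N(\partial_x\G)\le C\min(|x|^{-1/2},|x|^{-3/2}),\qquad N(\partial_{y'}\G)\le C|x|^{-3/2}.
\end{equation}
If $\nu$ is supported in $|y|\le a$ and $\bar\nu=\int\nu\,dy$, then Minkowski's inequality and \eqref{kernel} give
\begin{equation}\label{T}
\|Tf\|\le C\|f\|_\infty,\qquad\|\G\nu-T\bar\nu\|\le Ca^{1/2}\sup_x\int|\nu|\,dy ,
\end{equation}
because $\int\min(|x|^{-1/2},a|x|^{-3/2})\,dx\le Ca^{1/2}$.

Set $\Pi w(x)=\int w(x,y)e^{-|y|}\,dy$. The map $w\mapsto(\Pi w)e^{-|y|}$ is a projection, bounded for the norm $\|\cdot\|$.

\begin{lemma}\label{lin}
If $w$ is periodic, $\|w\|<\infty$ and $w=4Tw_0+E$, then $\|w-(\Pi w)e^{-|y|}\|\le C\|E\|$.
\end{lemma}

\begin{proof}
Let $q=w_0-E_0$. Taking traces, $(1+|\partial_x|)q=2w_0$, that is, $(|\partial_x|-1)q=2E_0$. The function $U=4Tq$ is even in $y$ and satisfies $U_y+U=-8TE_0$ for $y>0$. Thus
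$$
U=U_0e^{-|y|}-8\int_0^{|y|}e^{t-|y|}\,TE_0(x,t)\,dt .
$$
By Young's inequality and \eqref{T}, the last term has norm at most $C\|E\|$. So $w=U+4TE_0+E$ is within $C\|E\|$ of $U_0e^{-|y|}$, which is fixed by the projection.
\end{proof}

\subsection{Amplitude and phase}

Write $p=\Pi W$ and $V=W-pe^{-|y|}$. Since $\bar\mu=h+O(a^2)$, formulas \eqref{bc}, \eqref{rep} and \eqref{T} give $W=4TW_0+E$ with $\|E\|\le Ca^{3/2}$. Hence
\begin{equation}\label{V}
\|W\|\le Ca,\qquad\|V\|\le Ca^{3/2},\qquad h=-2p+O(a^{3/2}).
\end{equation}
Integrating $\Delta W=\mu$ against $e^{-|y|}$ yields
\begin{equation}\label{osc}
p''+p=n:=g+\int_0^h\big(e^{2\lambda y-|y|}-1\big)\,dy=O(a^{3/2}).
\end{equation}
The quantity
$$
J=\int_\R(W_x^2-W_y^2)\,dy-2\int_0^he^{2\lambda y}(W+P)\,dy
$$
does not depend on $x$. Indeed, since $W+P=0$ at $y=h$, both terms have derivative $2\int\mu W_x\,dy$. From $\Pi V=0$ we get
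$$
\int W_x^2=p'^2+\int V_x^2,\qquad\int W_y^2=2W_0^2-p^2-2V_0^2+\int V_y^2 .
$$
Setting $A=(p^2+p'^2)^{1/2}$ and $I=e^{2\lambda y}(W+P)-W_0-y/2$, we arrive at
\begin{equation}\label{J}
J=A^2+\int(V_x^2-V_y^2)\,dy+2V_0^2-\frac{g^2}2-2\int_0^hI\,dy .
\end{equation}
As $I=O(a^{3/2})$ in the strip, $J=A^2+O(a^{5/2})$. By \eqref{V}, $\max A\asymp a$, and so $A\asymp a$ everywhere. We may therefore write $p-ip'=Ae^{i\varphi}$, and \eqref{osc} gives
\begin{equation}\label{phase}
\varphi'=1-\frac{n\cos\varphi}{A}=1+O(a^{1/2}).
\end{equation}
Define the \emph{index} of $D$ as the integer $m$ such that $\varphi(x+L)=\varphi(x)+2\pi m$. By \eqref{V} and \eqref{phase},
\begin{equation}\label{index}
m\lambda=1+O(a^{1/2}),\qquad J=\tfrac14a^2\big(1+O(a^{1/2})\big),\qquad h=-a\cos\varphi+O(a^{3/2}).
\end{equation}

\subsection{Uniqueness}

\begin{lemma}\label{unique}
If $a_*$ is small, two such V-states with the same index and the same $J$ have the same $\lambda$ and differ by a rotation.
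\end{lemma}

\begin{proof}
We mark the second V-state with a tilde. The numbers $a$ and $\tilde a$ are comparable, and we write $a$ for the larger. We compare the two solutions at points of equal phase. Put
$$
\tau=\tilde\varphi^{-1}\circ\varphi,\qquad\beta=\|\tau'-1\|_\infty=O(a^{1/2}).
$$
Since the indices agree, $\tau(x+L)=\tau(x)+\tilde L$, and hence $|\lambda-\tilde\lambda|\le\beta$. For any quantity $f$ let $\delta f(x,y)=\tilde f(\tau(x),y)-f(x,y)$, which has period $L$. We will show that
$$
X=\|\delta W\|+\|\delta h\|_\infty+a\beta
$$
vanishes.

Subtract the two boundary conditions. Using \eqref{apriori} and $|\tilde P-P|\le Ca^2\beta$ in the strip, we find $\delta g=O(a^{1/2}X)$. Then \eqref{osc} and the definitions of $\mu$ and $I$ give
\begin{equation}\label{diffs}
\delta n=O(a^{1/2}X),\qquad\int|\delta\mu|\,dy\le CX,\qquad\overline{\delta\mu}=\delta h+O(aX),
\end{equation}
and $\delta I=O(a^{1/2}X)$ in the strip.

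Now write \eqref{rep} for $\tilde W$ at the point $(\tau(x),y)$, and substitute $\tau(x')$ for the variable of integration. The kernel becomes $\G(\tau(x)-\tau(x'),y,y')\tau'(x')$. By \eqref{kernel} and the mean value theorem, it differs from $\G(x-x',y,y')$ by a kernel whose $N$ is at most $C\beta\min(|x-x'|^{-1/2},|x-x'|^{-3/2})$. The source has mass $O(a)$ on each vertical line, so $\|\delta W-2T\delta W_0+\G\delta\mu\|\le Ca\beta$. By \eqref{T}, \eqref{diffs}, the bound for $\delta g$ and Lemma \ref{lin},
$$
\|\delta V\|\le C(a\beta+a^{1/2}X).
$$
Because the phases agree, $\delta p=\delta A\cos\varphi$ and $(\delta p)'=-\delta A\sin\varphi+O(a\beta)$. Since $\delta h=\delta g-2\delta W_0$, we conclude that
\begin{equation}\label{X}
X\le C(\|\delta A\|_\infty+a\beta).
\end{equation}

Next subtract the two identities \eqref{J}. We have $\delta J=0$, and every term on the right other than $A^2$ changes by $O(a^{3/2}X)$. Hence $\|\delta A\|_\infty\le Ca^{1/2}X$. Finally, $\tau'=\varphi'/(\tilde\varphi'\circ\tau)$ and \eqref{phase} give
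$$
a\beta\le Ca\|\delta(n/A)\|_\infty\le C\big(\|\delta n\|_\infty+a^{1/2}\|\delta A\|_\infty\big)\le Ca^{1/2}X .
$$
So \eqref{X} becomes $X\le Ca^{1/2}X$, and $X=0$. Thus $\tau$ is a translation, $\lambda=\tilde\lambda$ and $\tilde h\circ\tau=h$.
\end{proof}

\subsection{End of the proof of Theorem \ref{rigid}}

Suppose that $D$ is not the unit disc. By Lemma \ref{flat} we may assume $a\le a_*/2$. Let $m$ be the index of $D$. We compare $D$ with a curve of V-states leaving the unit disc at $\lambda=1/m$: translated discs if $m=1$, Kirchhoff's ellipses if $m=2$, and $D_m(s)$ if $m\ge3$.

As long as $a(s)\le a_*$, the index along this curve is continuous for $s>0$, and by \eqref{index} it equals $m$ for small $s$. So it equals $m$ throughout. The value $a(s)=a_*$ is reached. This is clear for $m\le2$. For $m\ge3$ we would otherwise have $\partial_r\Psi\ge1/(Cm)$ on the boundary for all $s$, because $\partial_y(W+P)\ge1/4$, and this contradicts (c).

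By \eqref{index} and continuity, $J(s)$ takes the value $J(D)$ before $a(s)$ reaches $a_*$. Lemma \ref{unique} then identifies $D$ with a patch of the curve, up to rotation. The case $m=1$ is excluded by $\lambda<1$. For $m\ge3$ the function $h$ of $D_m(s)$ is even, has period $L/m$ and is largest at $x=0$. So \eqref{phase} and \eqref{index} give $h=a\cos m\theta+O(a^{3/2})$. Hence $m\xi=a(1+O(a^{1/2}))$, and \eqref{shape} follows. \qed

\section{Singularities along the $m$-fold curves}

No smallness is assumed in this section.

\begin{teor}\label{global}
Let $m\ge3$, $s>0$ and $D=D_m(s)$. Then $0<\rho<1$, and $\Phi$ continues holomorphically across every point of $|w|=\rho$ except the $m$ points $\rho e^{2\pi ik/m}$. Near $w=\rho$ it is a convergent power series in $\sqrt{w-\rho}$ with nonzero linear term. Moreover, for some $b=b(m,s)>0$,
$$
a_{nm-1}=b\,n^{-3/2}\rho^{nm}\big(1+o(1)\big),\qquad n\to\infty .
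$$
\end{teor}

We first prove that the moments $u_k$ are nonnegative. This reduces the problem to the study of \eqref{ode} on the real axis.

\subsection{Continuation of $S_+$}

Suppose that $u_k\ge0$ for all $k\in\mathbb Z$ at some $s\ge0$. Let $r_*\le\infty$ be the radius of convergence of $S_+$. If it is finite, the point $r_*$ is singular, by Pringsheim's theorem. As $S_+$ is holomorphic near $[0,r_0]$, we get $r_*>r_0$. By \eqref{crest} we can fix $R\in(r_0,r_*)$ with $S(R)<R$ and $S_+(R)<\lambda R$. Positivity, and the maximum principle for $S/z$, give $\eta>0$ such that
\begin{equation}\label{delay}
|S_+(z)|\le(\lambda-2\eta)|z|\ \text{ in }\overline B_R,\qquad|S(z)|<|z|\ \text{ in }\overline B_R\setminus\overline D .
\end{equation}
Here $B_R=\{|z|<R\}$.

\begin{lemma}\label{stable}
Let $s_j\to s$, and mark the objects attached to $D_m(s_j)$ with an index $j$. For large $j$ the function $S_{+,j}$ is holomorphic in $B_R$, and $|S_j|\le|z|$ in $B_R\setminus D_j$. Moreover $S_{+,j}\to S_+$ uniformly in $B_R$.
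\end{lemma}

\begin{proof}
Let $R_j$ be the largest $r\le R$ such that $S_{+,j}$ is holomorphic in $D_j\cup B_r$ and
\begin{equation}\label{boot}
|S_{+,j}|\le(\lambda-\eta)|z|\ \text{ in }B_r,\qquad|S_j|\le|z|\ \text{ in }B_r\setminus D_j .
\end{equation}
Since $\nabla\psi_j\to\nabla\psi$ uniformly, the $R_j$ are bounded away from $0$.

Equation \eqref{ode} holds for $S_j$ in $B_{R_j}\setminus D_j$, and there the coefficient of $S_j'$ has modulus at least $\eta|z|/2$. So the $S_j'$ are uniformly bounded. Consequently the $S_{+,j}$ are uniformly bounded, and equicontinuous along rays, in the star-shaped sets $D_j\cup B_{R_j}$. They converge to $S_+$ in $D$. By Vitali's theorem and the equicontinuity, $S_{+,j}-S_+\to0$ uniformly on $D_j\cup B_{R_j}$. Then $S_j-S\to0$ uniformly on $B_{R_j}\setminus D_j$, and by \eqref{ode} so does $S_j'-S'$.

By Schwarz's lemma and \eqref{delay}, the first inequality in \eqref{boot} holds in $B_{R_j}$ with $3\eta/2$ in place of $\eta$. The second is strict on $\overline B_{R_j}\setminus\overline D_j$. Away from $\partial D$ this follows from \eqref{delay}. Near $\partial D$ it follows by integrating $\partial_r(|z|-|S_j|)>0$ outwards from $\partial D_j$; see \eqref{crest}.

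Suppose that $R_j<R$, and let $|z|=R_j$. If $z\in\overline D_j$, then $S_{+,j}$ is holomorphic near $z$. If not, then $|S_j(z)|<R_j$, so the equation
\begin{equation}\label{ode2}
S'=\frac{(1-\lambda)S-S_-(z)}{\lambda z-S_+(S)}
\end{equation}
for the $j$-th patch has a holomorphic right-hand side near $(z,S_j(z))$. Hence $S_j$ and $S_{+,j}$ continue across $z$. The strict inequalities above, and \eqref{crest} for $D_j$, show that \eqref{boot} persists for some $r>R_j$. This is a contradiction, so $R_j=R$.
\end{proof}

\subsection{The sign of the moments}

Let $[f]_k$ be the coefficient of $z^{mk}$ in a Laurent series $f$. In the situation above we can expand \eqref{F} on a circle $r_0<|z|<R$, obtaining
\begin{equation}\label{coef}
\Big(\lambda-\frac1{mk}\Big)u_k=[H\circ S]_k\quad(k\ge1),\qquad\lambda u_k=[H\circ S]_k\quad(k\le-1).
\end{equation}
The important point is that $H\circ S=\sum_{i\ge1}u_iS^{mi}/(mi)$ is a power series in the moments with nonnegative coefficients.

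\begin{lemma}\label{pos}
For every $s>0$ we have $u_k\ge0$ for all $k$, $u_k>0$ for $k\ge1$, and $\lambda>1/m$.
\end{lemma}

\begin{proof}
Let $\Sigma$ be the set of $s\ge0$ at which all moments are nonnegative. It is closed and contains $0$. If $0<s\in\Sigma$, then since $m\ge3$ the term $i=1$ gives
$$
\Big(\lambda-\frac1{mk}\Big)u_k\ge\frac1m u_1^3u_{k-1},\qquad k\ge1 .
$$
As $u_1>0$, we get $\lambda>1/m$ and, by induction, $u_k>0$ for $k\ge1$. It remains to prove that $\Sigma$ is open.

Let $s_j\to s\in\Sigma$. Fix $x\in(r_0,R)$, and put $\vartheta=(S(x)/x)^m<1$. Choose $K\ge2$ with
\begin{equation}\label{gap}
\lambda-\frac1{mK}>\frac{\vartheta^K}{mK}+\frac{S_+(S(x))}x .
\end{equation}
If $s>0$, any large $K$ will do, by \eqref{delay}. If $s=0$ we take $K=2$. In both cases $u_{k,j}\ge0$ for $0\le k<K$ and large $j$; when $s=0$ this is \eqref{u1}.

A hat will mean that each moment is replaced by its modulus. By Lemma \ref{stable} and Cauchy's estimates, $\hat S_j(x)\to S(x)$ and $\hat S_{+,j}(\hat S_j(x))\to S_+(S(x))$. Also \eqref{coef} holds for $D_j$, with absolutely convergent expansions. Drop the index $j$ and put $v_k=|u_k|-u_k$ and $v=\sum v_kx^{mk}$. For each $k$ with $v_k\ne0$, \eqref{coef} gives
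$$
\Big(\lambda-\frac1{mK}\Big)v_k\le-2[H\circ S]_k\le[\hat H\circ\hat S-H\circ S]_k .
$$
All coefficients of $\hat H\circ\hat S-H\circ S$ are nonnegative. Multiply by $x^{mk}$, sum, and change the factors of each monomial one at a time. This gives
$$
\Big(\lambda-\frac1{mK}\Big)v\le\sum_{k\ge K}v_k\frac{\hat S(x)^{mk}}{mk}+\hat S_+(\hat S(x))\frac vx
\le\Big(\frac{(\hat S(x)/x)^{mK}}{mK}+\frac{\hat S_+(\hat S(x))}{x}\Big)v .
$$
By \eqref{gap}, $v=0$ for large $j$, that is, $s_j\in\Sigma$.
\end{proof}

\subsection{The branch point}

\begin{lemma}\label{branch}
Let $s>0$. Then $r_*<\infty$, and $S(z)<z$ on $(r_0,r_*)$. The limit $\zeta_*$ of $S(z)$ as $z\uparrow r_*$ satisfies
\begin{equation}\label{star}
\zeta_*<r_*,\qquad S_+(\zeta_*)=\lambda r_* .
\end{equation}
Near $r_*$ the function $S$ is a convergent power series $\zeta_*-b_1\sqrt{r_*-z}+\cdots$ in $\sqrt{r_*-z}$, with $b_1>0$.
\end{lemma}

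\begin{proof}
Let $(r_0,z_0)$ be the largest interval of this form in $(r_0,r_*)$ on which $S(z)<z$. Equations \eqref{F} and \eqref{ode} hold there. The factor $\lambda z-S_+(S)$ is positive at $r_0$. If it vanished in the interval, \eqref{ode} would give $S_+(z)=\lambda S<\lambda z=S_+(S)$, although $S_+$ is increasing. So it stays positive. Hence $u_1(u_1z^{m-1})^{m-1}<\lambda z$, and $z_0<\infty$.

Suppose that $S(z)\to z_0$ as $z\uparrow z_0$. Then $F(z_0,z_0)=c=F(r_0,r_0)$ and $S_+(z_0)\le\lambda z_0$. Since $S_+(x)/x$ is strictly increasing, $\frac d{dx}F(x,x)=2(\lambda x-S_+(x))>0$ on $(r_0,z_0)$, which is impossible. Thus $z_0=r_*$ and $\zeta_*<r_*$.

If $S_+(\zeta_*)<\lambda r_*$, equation \eqref{ode2} would continue $S$ across $r_*$, against Pringsheim's theorem. This proves \eqref{star}. At $(r_*,\zeta_*)$ the numerator in \eqref{ode2} equals
$$
M=S_+(r_*)-\lambda\zeta_*>\lambda(r_*-\zeta_*)>0 .
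$$
So $S$ is increasing near $r_*$, and its inverse $z(\zeta)$ solves
$$
\frac{dz}{d\zeta}=\frac{\lambda z-S_+(\zeta)}{(1-\lambda)\zeta-S_-(z)} ,
$$
whose right-hand side is holomorphic near $(\zeta_*,r_*)$. Therefore $z(\zeta)$ is holomorphic at $\zeta_*$, with $z'(\zeta_*)=0$ and $z''(\zeta_*)=-S_+'(\zeta_*)/M<0$. Inverting it gives the expansion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{global}]
The function $\partial_\theta\log|\Phi(re^{i\theta})|$ is bounded and harmonic in the sector $r>1$, $0<\theta<\pi/m$. It vanishes on the two rays and is negative on the arc, by (b). So it is negative in the sector, and
$$
|\Phi(w)|<\Phi(|w|)\qquad\text{if }|w|>1\text{ and }w^m\notin(0,\infty).
$$
Define $w_*>1$ by $\Phi(w_*)=r_*$. On the unit circle $\Phi(1/w)=S(\Phi(w))$. The function $S$ is holomorphic in $B_{r_*}\setminus D$. So the right-hand side is holomorphic near every point of $1\le|w|\le w_*$ except the $m$ points $w_*e^{2\pi ik/m}$. Since $\Phi'(w_*)>0$, at those points it has the singularity described in Lemma \ref{branch}. Hence
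\begin{equation}\label{rho}
\rho=1/w_* .
\end{equation}
The series $1+\sum_{n\ge1}a_{nm-1}t^n$ thus has just one singularity on its circle of convergence, at $t=\rho^{-m}$. There it is a power series in $\sqrt{1-\rho^mt}$ with negative linear term. Darboux's method \cite[Chapter VI]{FS} gives the asymptotics of the coefficients.
\end{proof}

\section{Optimal smoothness of rotating vortex patches}

We can now state the main result. For $m\ge3$ there is a unique formal power series $\sigma(z)=z^{m-1}+\cdots$ such that
\begin{equation}\label{sigma}
\sigma'(z)\big(z-m\,\sigma(\sigma(z))\big)=(m-1)\sigma(z).
\end{equation}
Indeed, for $n\ge m$ the equation expresses $n-m+1$ times the $n$-th coefficient through earlier ones. Let $R_m$ be the radius of convergence of $\sigma$.

\begin{teor}\label{main}
There are absolute constants $\ep_0>0$ and $C$ with the following property. Let $D$ be a V-state with $0<\Omega<1/2$ which satisfies \eqref{hyp} and is neither a disc nor an ellipse. Then a rotation of $D$ is $D_m(s)$ for some $m\ge3$, the conclusions of Theorem \ref{global} hold for it, and
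$$
\rho^m=\kappa\,\frac{\xi}{(m\xi)^{-2/(m-2)}-1},\qquad C^{-1}\le\kappa\le C .
$$
Moreover, $\kappa\to1$ when $m\to\infty$ and $m\xi\to0$. For fixed $m$ we have $0<R_m<\infty$ and
$$
\rho=\big(1+o(1)\big)\,R_m^{-1}\,\xi^{1/(m-2)},\qquad\xi\to0 .
$$
\end{teor}

\begin{proof}[Outline of the proof]
By Theorems \ref{rigid} and \ref{global}, only $\rho$ has to be computed. It is essentially $1/r_*$, and $r_*$ is characterized by \eqref{star}. Positivity of the moments shows that $S_+$ is comparable to its first term all the way to $r_*$, which turns \eqref{star} into an algebraic relation. The constant for fixed $m$ is found by rescaling.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Recall that $\ep=m\xi$ is small. Put
$$
Z=u_1r_*^m,\qquad Z_0=\ep^{-2/(m-2)}-1 .
$$
By \eqref{u1} and \eqref{shape}, $u_1=\xi(1+O(\ep^{1/2}))$. By the maximum principle, $|\Phi(w)/w|=1+O(\xi)$ for $|w|\ge1$. So \eqref{rho} gives
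\begin{equation}\label{kappa}
\rho^m=r_*^{-m}(1+O(\ep)),\qquad\kappa=\frac{Z_0}Z\big(1+O(\ep^{1/2})\big).
\end{equation}

Let $q(z)=\sum_{k\ge2}u_kz^{mk}$. Lemma \ref{pos} gives $\lambda-\frac1{mk}\ge\lambda/2$ for $k\ge2$, and $H(x)\le xS_+(x)/m$. Summing \eqref{coef} over $k\ge2$ we obtain
\begin{equation}\label{tail}
q(z)\le\frac2{m\lambda}\,S(z)\,S_+(S(z)),\qquad r_0<z\le r_* .
\end{equation}
Since $r_0S(r_0)=r_0^2=1+O(\xi)$ and $u_0=1$, we also have
\begin{equation}\label{small}
r_0S_+(r_0)\le C\xi,\qquad1\le zS_-(z)\le1+C\xi\quad(z\ge r_0).
\end{equation}

We first bound $Z$ from below. By \eqref{crest} and Lemma \ref{branch}, the minimum of $S$ on $[r_0,r_*]$ is attained at an interior point $z_1$, and $S(z_1)<r_0$. By \eqref{tail} and \eqref{small}, $q(z_1)\le C\xi$. By \eqref{ode}, $z_1S_+(z_1)=\lambda z_1S(z_1)\ge\lambda$. Therefore
$$
Z\ge u_1z_1^m\ge\lambda-C\xi\ge\frac1{2m}.
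$$

Next let $U=r_*\zeta_*=r_*S_-(r_*)+Z+q(r_*)$. By \eqref{tail} and \eqref{star}, $q(r_*)\le2U/m$. Hence
$$
1+Z\le U\le\frac{1+C\xi+Z}{1-2/m},\qquad\text{and so}\qquad U^{m-1}\asymp(1+Z)^{m-1},\quad q(r_*)\le CZ .
$$
Since $S_+(x)/x^{m-1}$ is increasing, \eqref{star} gives
$$
u_1\zeta_*^{m-1}\le\lambda r_*\le u_1\zeta_*^{m-1}\Big(1+\frac{q(r_*)}Z\Big).
$$
Thus $u_1U^{m-1}\asymp r_*^m/m$, which can be rewritten as
\begin{equation}\label{alg}
\Big(\frac{1+Z}{1+Z_0}\Big)^{m-2}=\ep^2(1+Z)^{m-2}\asymp Y,\qquad Y:=\frac{mZ}{1+Z}\in\Big[\frac13,m\Big].
\end{equation}
Taking logarithms, we find $|Z_0-Z|\le C(1+Z)\log(2+Y)/m$, that is,
$$
\Big|\frac{Z_0}Z-1\Big|\le C\,\frac{\log(2+Y)}Y .
$$
If $Y\le m/2$, then $(1+Z)^m\le e^{2Y}$, and \eqref{alg} forces $Y\ge\log(1/\ep)-C$. So in all cases $Y\ge\min\{m/2,\log(1/\ep)-C\}$. By \eqref{kappa}, $\kappa\to1$ as $m\to\infty$ and $\ep\to0$. In particular $\kappa\asymp1$ when $m$ exceeds an absolute constant and $\ep_0$ is small. For the remaining values of $m$, \eqref{alg} gives $Z\asymp1+Z\asymp1+Z_0\asymp Z_0$, and again $\kappa\asymp1$.

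Finally fix $m$ and let $\xi\to0$. Dilate the patch by the factor $u_1^{1/(m-2)}$, keeping the same names for all objects. Equations \eqref{F} and \eqref{star} keep their form. Now $S_+=z^{m-1}+\cdots$, while $c\to0$, $\lambda\to1/m$, and $S_-\to0$ on $(0,\infty)$ by \eqref{small}. By what we have just proved, $r_*$ stays between two positive constants. Also $S_+(r_*)\le r_*$.

Along a subsequence, $r_*\to r>0$, $\zeta_*\to\zeta\le r$, and $S_+$ converges in $B_r$ to a function with nonnegative coefficients. The primitives $H$ are uniformly Lipschitz on $[0,r_*]$, so we may pass to the limit in \eqref{F} up to the endpoint. Denote the limits of $H$ and $F$ by $H_\infty$ and $F_\infty$. We get $F_\infty(x,H_\infty'(x))=0$ for $0<x<r$, and differentiating gives \eqref{sigma}. Thus $H_\infty'=\sigma$ and $r\le R_m$. We also get
$$
F_\infty(r,\zeta)=0,\qquad H_\infty(\zeta)\le\frac{r\zeta}{m^2},
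$$
the latter from $H(\zeta_*)\le\zeta_*S_+(\zeta_*)/m$ and \eqref{star}. If $\zeta=r$, these relations give $r^2/m\le2r^2/m^2$, which is false. So $\zeta<r$, and \eqref{star} yields $\sigma(\zeta)=r/m$.

The strictly concave function $F_\infty(r,\cdot)$ therefore has a critical zero at $\zeta$, and no other zero in $[0,r]$. If $r<R_m$, it follows that $\sigma(r)=\zeta$. Then \eqref{sigma} at $z=r$ gives $\sigma(r)=0$, which is absurd. Hence $r=R_m$ for every subsequence. Undoing the dilation, $r_*\sim R_m\,\xi^{-1/(m-2)}$, and \eqref{kappa} completes the proof.
\end{proof}

\begin{remark}
The smallness in \eqref{hyp} cannot be dropped. The patches with corners of \cite{HTZ} satisfy \eqref{hyp} with a large absolute constant in place of $\ep_0$. They also converge uniformly to the circle as $m\to\infty$, so uniform closeness at a scale independent of $\lambda$ is not enough. We have not computed an explicit $\ep_0$. We do not know the nature of the singularities of $\Phi$ for V-states that are neither close to the circle nor on one of the curves $D_m$.
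\end{remark}

\end{document}
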